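\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\parag}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\epsilon}
\newcommand{\QED}{\hfill$\blacksquare$\par\medskip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\md}{mod}

\title{The Mandelbrot set resembles the filled Julia set\\ at every parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At every point $c$ of the Mandelbrot set, the magnifications of the Mandelbrot set and those of the filled Julia set of $z^2+c$ have the same Hausdorff limits. No assumption on recurrence, renormalization or a priori bounds is needed. In particular, the Mandelbrot set is hairy at every Siegel or Cremer parameter.
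\end{abstract}

\section{Similarity between $M$ and $K$}

Let $K(c)$ be the filled Julia set of $f_c(z)=z^2+c$, and let $M$ be the Mandelbrot set. A \emph{limit model} of a closed set $X$ at $a\in X$ is a limit of $\rho_k^{-1}(X-a)$, where $\rho_k\in\C^*$ tends to $0$. Limits are taken in the Hausdorff topology of the sphere, after adding $\infty$. We write $\Tan(X,a)$ for the set of limit models, and call $X$ \emph{hairy} at $a$ if $\Tan(X,a)=\{\C\}$.

\begin{thm}[Similarity at every parameter]\label{main}
For every $c_*\in M$,
$$\Tan(M,c_*)=\Tan(K(c_*),c_*).$$
\end{thm}

\begin{cor}[Hairiness]\label{hairy}
If $f_{c_*}$ has an indifferent cycle, then $M$ and $K(c_*)$ are both hairy at $c_*$.
\end{cor}

\parag{Earlier results.}
Tan Lei \cite{TL} proved similarity at Misiurewicz parameters, and Rivera-Letelier \cite{RL1} at semi-hyperbolic ones. Kawahira \cite{Ka} obtained common limit models in both cases from the principle of Zalcman's lemma. Theorem \ref{main} removes the hypothesis on the parameter from his theorem and treats all sequences of scales. Unlike these results, it does not assert that the ratio of the two scales is constant.

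For recurrent parameters, similarity is known almost everywhere for harmonic measure (Graczyk--\'Swi\c{a}tek \cite{GS}) and at the Fibonacci point (Wenstrom \cite{Wen}). McMullen \cite{Mc1,Mc2} proved hairiness of $K(c_*)$ for Feigenbaum maps with a priori bounds and for Siegel maps of bounded type. Lyubich \cite{Ly2} proved hairiness of $M$ at such Feigenbaum points, as conjectured by Milnor. A priori bounds for all parameters are conjectured in \cite{Du}; we do not use them.

The proof studies small round discs in the basin of infinity, called holes. It has three parts:
\begin{enumerate}
\item a hole near the critical value which never comes back gives an almost affine correspondence between the two planes (Section \ref{s:phase});
\item if the critical orbit is strongly expanding at one scale, smaller holes never come back (Section \ref{s:gap});
\item if it is strongly expanding at no scale, there are no small holes near the critical value (Section \ref{s:bal}).
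\end{enumerate}
To control the shape of pullbacks we choose domains at random, using Werner's measure on loops (Section \ref{s:loops}).

\parag{Notation.}
$\D(x,r)$ is the disc of center $x$ and radius $r$, and $\D(r)=\D(0,r)$. We assume $1/5\le|c|\le3$, and write $f=f_c$ and $z_n=f^n(z)$. Thus $c_0=c$. Put
$$A_n=\{c_0,\dots,c_{n-1}\},\quad a_n=|Df^n(c)|,\quad d_n=\dist(c_n,A_n),\quad \tau_n=\frac{d_n}{a_n},\quad R_n=\min_{1\le p\le n}|c_p-c|.$$
The critical values of $f^n$ form the set $A_n$. A \emph{pullback} of a domain is a component of its preimage under an iterate.

Most arguments concern a sequence of maps. We suppress its index and pass to subsequences freely. We write $a\lesssim b$ for $a=O(b)$, $a\asymp b$ for $a\lesssim b\lesssim a$, and $a\ll b$ for $a=o(b)$. The letters $C$ and $\kappa$ denote large and small positive constants, which may change from line to line.

\section{Holes}

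\parag{Definitions.}
A \emph{hole} is a disc $H=\D(x,r)$ such that some $f^N$ maps $\D(x,2r)$ injectively onto a subset of $\{100\le|z|\le C\}$ of diameter between $\kappa$ and $1$. The Green function varies by a factor less than $2$ on $H$, so the sets $H_n=f^n(H)$ are pairwise disjoint. Pulling back a disc near $\infty$ gives two kinds of examples. If $c\in M$, every bounded point $x\notin K(c)$ is the center of a hole of radius $\asymp\dist(x,K(c))$. If $c\notin M$, then $c$ is the center of a hole.

The hole is \emph{near $c$} if $r\to0$ and $|x-c|\lesssim r$. It is \emph{isolated} if moreover $\inf_{n\ge1}\dist(c,H_n)\gg r$.

\begin{lem}[Isolation]\label{iso}
Let $c_*$ belong to the Julia set of $f_{c_*}$, let $c\to c_*$, and let $H=\D(x,r)$ be a hole near $c$. If $c=c_*$ or $x=c$, then $H$ is isolated.
\end{lem}

Let $H$ be isolated, and choose $t$ with $r\ll t\ll\inf_{n\ge1}\dist(c,H_n)$. A \emph{marker} is an escaping point $z$ with $|z_n-c|\ge t$ for all $n\ge1$. For parameters $\gamma$ near $c$ it has a holomorphic continuation $z(\gamma)$, obtained by fixing the B\"ottcher coordinate of a high iterate. Put $x'=x+r/2$ and
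$$w_\gamma(z)=\frac{z-x(\gamma)}{x'(\gamma)-x(\gamma)},\qquad \zeta(\gamma)=w_\gamma(\gamma).$$
The \emph{ratio} of three distinct points $z^1,z^2,z^3$ is $(z^3-z^1)/(z^2-z^1)$. Its variation is measured in the hyperbolic metric of $\C\setminus\{0,1\}$.

\begin{lem}[Phase and parameter]\label{phase}
Let $H$ be an isolated hole near $c$.
\begin{enumerate}[\rm(1)]
\item Every hole of radius $\asymp r$ near $c$ is isolated.
\item The germ $\zeta$ has a univalent inverse $\gamma$ on a disc $\D(\rho)$ with $\rho\to\infty$. On this disc $\gamma=c+o(1)$, all markers can be continued, and their ratios vary by $o(1)$ uniformly.
\end{enumerate}
\end{lem}

These lemmas are proved in Sections \ref{s:loops}--\ref{s:bal}. By Koebe's theorem, $\gamma$ is asymptotically affine on bounded sets. If $x=c$, then
\begin{equation}\label{scale}
|\gamma'(0)|\asymp\dist(c,M).
\end{equation}
Indeed, the derivative of $f_\gamma^N(\gamma)-x_N(\gamma)$ at $\gamma=c$ is $Df^N(c)(x'-x)\zeta'(c)$. So the Riemann map $\Phi_M$ of $\C\setminus M$ satisfies $2^N|\Phi_M'(c)|\asymp|\zeta'(c)|$. Since $|\Phi_M(c)|-1\asymp2^{-N}$, Koebe's theorem gives \eqref{scale}.

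\parag{Proof of Theorem \ref{main}.}
Write $K=K(c_*)$. If $c_*$ is interior to $K$, there is an attracting or a parabolic cycle. Then $c_*$ is interior to $M$, or is the cusp of a hyperbolic component, or is a point of tangency of two smooth components \cite{Mi}. Both sets are hairy in these cases. Assume from now on that $c_*\in\partial K$.

A limit model of $K$ other than $\C$ gives a hole near $c=c_*$ at the corresponding scale. A limit model of $M$ other than $\C$ gives parameters $c\to c_*$ with $\dist(c,M)\asymp|c-c_*|$. The hole centered at $c$ has radius tending to $0$, since the iterates of $f_{c_*}$ are not normal at $c_*$. In both situations the two lemmas apply, and $c_*=\gamma(\zeta_*)$ with $\zeta_*$ bounded, by \eqref{scale}. Let
$$\mathcal K=\lim w_{c_*}(K),\qquad \mathcal M=\lim\gamma^{-1}(M).$$
We show that $\mathcal K=\mathcal M$. Note that Lemma \ref{phase} applies again at each $\gamma(\zeta)$ with $\zeta$ bounded, to the continuation of $H$.

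If $w\notin\mathcal K$, then $f_{c_*}$ has a hole of definite size at $w$ in the coordinate $w_{c_*}$. It is isolated, so for a suitable $t$ it consists of markers, and it moves by $o(1)$ in the coordinate $w_\gamma$. Hence the critical value escapes for all $\zeta$ in a fixed neighborhood of $w$, and $w\notin\mathcal M$.

If $w\notin\mathcal M$, put $\tilde c=\gamma(w)$, so that $\dist(\tilde c,M)\asymp|\gamma'(0)|$. The hole $\tilde H$ centered at $\tilde c$ is isolated by Lemma \ref{iso}. Its size in the coordinate $w_{\tilde c}$ is bounded, for otherwise $H$ would be a negligible part of it and could not be a hole. Suppose that this size tends to $0$. Apply Lemma \ref{phase} and \eqref{scale} to $\tilde H$, with $x,x'$ among the markers. We find that $\zeta$ is almost constant on a disc of radius $\asymp\dist(\tilde c,M)$, which is absurd. So $\tilde H$ has definite size. Continuing it to $c_*$ gives $w\notin\mathcal K$.

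Limit models may be multiplied by any nonzero constant. We have therefore proved $\Tan(M,c_*)\setminus\{\C\}=\Tan(K,c_*)\setminus\{\C\}$. Each set $\Tan$ is a decreasing intersection of continua, so it is a nonempty continuum. Two such sets cannot differ by exactly one point.\QED

\section{Pullbacks of random domains}\label{s:loops}

\parag{Werner's measure.}
We identify a Jordan domain with its boundary. The outer boundaries of Brownian loops define a measure on Jordan domains \cite{We}, which we call \emph{mass}. It has the following properties.
\begin{itemize}
\item[(W1)] A conformal isomorphism $D\to D'$ carries the mass of loops in $D$ to the mass of loops in $D'$.
\item[(W2)] The loops which go around a given annulus, inside it, have positive mass.
\item[(W3)] The domains which contain $0$, do not contain $\D(1)$, and have diameter at least $R$, have mass tending to $0$ as $R\to\infty$.
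\end{itemize}
The first two are proved in \cite{We}. For (W3), the Brownian loops surrounding $0$ with diameter in $[R,2R]$ have finite mass independent of $R$. Those in question cross about $\log R$ dyadic annuli without disconnecting $\D(1)$ from $\infty$. By the standard disconnection estimate \cite{La} their mass is $O(R^{-\kappa})$, which is summable over dyadic $R$.

\medskip
Call a Jordan domain $\Delta\ni0$ \emph{$r$-good} if every pullback of $\Delta$ containing $c$ has diameter $\lesssim r$.

\begin{lem}\label{good}
Let $r\ll t$, and let $\mathcal D$ be a family of Jordan domains containing $\D(\sqrt t)$, of mass $\gtrsim1$. Suppose that
\begin{enumerate}[\rm(a)]
\item they avoid the orbit of a point $x$ with $|x-c|\lesssim r$; or
\item they avoid $A_n$, where $\tau_n\lesssim r$.
\end{enumerate}
Then $\mathcal D$ contains an $r$-good domain.
\end{lem}

\parag{Proof.}
A \emph{child} of $\Delta$ is a univalent pullback containing $c$. A domain is a child of at most one $\Delta$, because injectivity is lost after covering $0$. Almost every loop avoids the critical orbit. So by (W1), the domains having a child in a given family have mass at most the mass of that family.

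In case (a) no child contains $x$. By (W3), outside a subfamily of small mass, all children have diameter $\le Cr$.

In case (b), let $m\ge n$ be minimal with $c_m\in\Delta$, if there is such an $m$. It gives a child $W$, and $f^n(W)$ avoids $A_n$ by minimality. Hence $W$ contains no disc about $c$ of radius greater than $4\tau_n$. By (W3) we may assume $\diam W\le Cr$. All later children omit the point of $W$ which $f^m$ sends to $0$, so (W3) applies to them too.

Finally, let $W\ni c$ be a non-univalent component of $f^{-m}(\Delta)$. Take the last $k<m$ with $0\in f^k(W)$. Then $f^{k+1}(W)$ is a child, so $f^k(W)\subset\Delta$. We conclude by induction on $m$.\QED

The next construction is due to Rivera-Letelier \cite{RL2}.

\begin{lem}\label{nice}
Suppose that an $r$-good domain $\Delta$ contains $\D(\sqrt t)$, and let $r\ll s\ll t$. There is a simply connected domain $V$ with $\D(\sqrt s)\subset V\subset\D(2\sqrt s)$ such that every other pullback of $V$ meeting $V$ lies in $V$ and has diameter $\ll\sqrt s$.
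\end{lem}

\parag{Proof.}
Put $B=\D(\sqrt s)$. We claim that a component $Y$ of $f^{-n}(2B)$, $n\ge1$, which meets $2B$ has diameter $\ll\sqrt s$. Let $\tilde Y\supset Y$ be the corresponding pullback of $\Delta$. If $0\in f^k(\tilde Y)$ with $0<k<n$, then $f^k(\tilde Y)\subset B$, and we use induction on $n$. If $0\in\tilde Y$, then $\diam \tilde Y\lesssim\sqrt r$. Otherwise $\tilde Y$ is univalent and omits $0$, and Koebe's theorem applies.

Let $V_n$ be the component of $\bigcup_{k\le n}f^{-k}(B)$ containing $0$. It is covered by $B$ and by components of the sets $f^{-k}(V_{n-k})$, $k\ge1$, which meet $B$. So $V_n\subset2B$ by induction. A pullback of $\bigcup V_n$ is contained in this union or disjoint from it. Let $V$ be the union with its bounded complementary components filled in. Fillings of disjoint domains are nested or disjoint, so the claim finishes the proof.\QED

Pullbacks of $V$ are nested or disjoint, and no point of $\partial V$ ever enters $V$. The maximal pullbacks are called \emph{landing domains}. They are univalent.

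\section{Proof of Lemma \ref{phase}}\label{s:phase}

The orbits of markers avoid $\D(\sqrt t)$. By Lemma \ref{good}(a), fix an $r$-good domain $\Delta_0$ between $\D(\sqrt t/2)$ and $\D(\sqrt t)$. Let $r\ll s\ll t$ and $S=\D(c,s)$.

\parag{Proof of (1).}
Suppose that a point $z$ of the second hole first returns to $S$ at time $k+1$. The pullback of $\Delta_0$ along $z,\dots,z_k$ is univalent, since an intermediate pullback containing $c$ would lie in $S$. It omits $c$ or has diameter $\lesssim r$. So $|Df^k(z)|\gtrsim\sqrt t/r$. The image of the doubled hole under $f^k$ then contains $0$, contrary to injectivity.\QED

Part (2) rests on an infinitesimal statement. In it, $x'$ may be any marker with $|x'-x|\asymp r$.

\begin{prop}\label{speed}
We have $\zeta'(c)\neq0$, and the hyperbolic speed of the ratio of any three markers is $o(|\zeta'(c)|)$.
\end{prop}

\subsection{Proof of Proposition \ref{speed}}

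We use the push-forward of quadratic differentials, as in Levin \cite{Le}. Write $f_*q(z)=\sum_{f(u)=z}q(u)/f'(u)^2$ and $\|q\|=\int|q|$.

\parag{An almost invariant differential.}
A marker $p$ has velocity $v(p)=-\sum_{n\ge1}1/Df^n(p)$. Direct computation shows that
$$Q_p(z)=\sum_{n\ge0}\frac1{Df^n(p)(z-p_n)}\quad\text{satisfies}\quad Q_p-f_*Q_p=\frac1{z-p}-\frac{v(p)}{z-c},\qquad Q_p(0)=2v(p).$$
To a moving triple with ratio $\xi$ associate $q=\frac1{z-z^3}-\frac{1-\xi}{z-z^1}-\frac\xi{z-z^2}$. Let $\langle q\rangle$ be the sum of the residues times the velocities of the poles. Then $\langle q\rangle=(z^2-z^1)\xi'$. The hyperbolic speed of $\xi$ is a constant multiple of $|\langle q\rangle|/\|q\|$, since the Teichm\"uller and hyperbolic metrics agree on $\C\setminus\{0,1\}$.

Let $q_0$ correspond to $(x,x',c)$, where $c$ has velocity $1$. Then $\|q_0\|\lesssim r$. If the proposition fails, there is a multiple $q_1$, possibly zero, of the differential of three markers such that $\langle q_1\rangle=\langle q_0\rangle$ and $\|q_1\|\lesssim r$. Let $Q$ be the combination of the $Q_p$ whose coefficients are the residues of $q_1-q_0$ at the markers. Then
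$$Q-f_*Q=q_1-q_0,\qquad Q(0)=2,$$
and $Q$ is holomorphic on $\D(\sqrt t)$. With $m=\max_{|z|\le\sqrt t/4}|Q|$ we have
\begin{equation}\label{nearc}
Q=q_1+\frac{1-\zeta}{z-x}+\frac{\zeta}{z-x'}+O(m/t)\quad\text{on }S.
\end{equation}
If a bounded set $W$ has pairwise disjoint iterated preimages, then
\begin{equation}\label{flux}
\int_W|Q|\le\|q_1-q_0\|\lesssim r.
\end{equation}
To see this, pair $Q-f_*Q$ with the sum of all pullbacks of the Beltrami coefficient $1_W|Q|/Q$.

\parag{Sums over inverse branches.}
Let $\Delta$ be $r$-good and avoid the orbit of $x$. Let $\Delta'\supset\D(\sqrt s)$ be a subdomain of bounded hyperbolic diameter in $\Delta$. Follow all backward orbits of a point $z\in\Delta'$, stopping each one when it enters $S$. All inverse branches $\phi$ met in this way are univalent on $\Delta$.

Each $\phi(\Delta)$ has diameter $\lesssim r$ or omits $c$. In the second case $|\phi-c|$ varies by a bounded factor on $\Delta'$. Consequently, if $\phi(\Delta')$ meets $S$ it lies in $\D(c,Cs)$, and if $\phi(z)\notin S$ it misses $\D(c,\kappa^2s)$. The latter fact implies that the sets $\phi(\D(\kappa\sqrt s))$ are pairwise disjoint. If $q$ is the reciprocal of a polynomial of degree at most three without zeros in $\phi(\Delta)$, Koebe's theorem gives
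\begin{equation}\label{harnack}
|q(\phi(z))|\,|\phi'(z)|^2\lesssim\frac1s\int_{\phi(\D(\kappa\sqrt s))}|q|.
\end{equation}
Define, at any point $z$,
$$F(z)=\sum\frac{\phi'(z)^2}{\phi(z)-x},$$
summing over the backward orbits stopped in $S$. Thus $F=1/(z-x)$ on $S$ and $F=f_*F$ elsewhere. By \eqref{harnack}, the sum of the absolute values is $O(1)$ on $\Delta'$.

Take first $\Delta=\Delta_0$ and $\Delta'=\D(\sqrt t/4)$. Expand $Q(z)$ by substituting $Q=q_1-q_0+f_*Q$ repeatedly, and use \eqref{nearc} on arrival in $S$. The remainder tends to zero by \eqref{harnack}, because $Q$ has finitely many poles in a bounded set, all simple and omitted by the branches. We obtain
$$Q=F+O\Big(\frac rs\log\frac sr\Big)+O\Big(\frac{ms}t\Big)\quad\text{on }\Delta'.$$
Hence $m\lesssim1$, and $F=2+o(1)$ on $\D(C\sqrt s)$. So $F=(1+o(1))/(z-x)$ on $\D(c,Cs)$.

For a general $\Delta$, stop each branch as soon as $\phi(\Delta')$ meets $S$. This rule does not depend on $z$, and $F=\sum(F\circ\phi)\phi'^2$ over these branches. Therefore
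\begin{equation}\label{hol}
F=\Phi+o(1)\ \text{ on }\Delta',\qquad \Phi\text{ holomorphic},\quad|\Phi|\lesssim1,\quad\Phi(0)\to2.
\end{equation}

\parag{The closest pair.}
Let $Z=\{x_n\}_{n\ge0}$ and $r_n=r|Df^n(x)|$. Let $x_l,x_i$, with $l<i$, be two points of $Z$ at minimal distance $d$. Then $d\to0$. Call a point of $Z$ \emph{nearby} if it is within $O(d)$ of $x_l$. Each disc of radius $O(d)$ contains boundedly many points of $Z$. Nearby points satisfy $r_n\lesssim d$, as the $H_n$ are disjoint. We use the following fact.

\begin{itemize}
\item[$(*)$] Let $\Gamma$ be a Jordan domain of fixed shape at scale $d$, whose boundary is at distance $\gtrsim d$ from $Z$. Suppose that $x_n\in\Gamma$, and that all $x_k\in\Gamma$ with $k<n$ satisfy $r_k\gtrsim d$. Then the branch of $f^{-n}$ sending $x_n$ to $x$ is univalent on $\Gamma$.
\end{itemize}
Suppose not, and consider the loops in a thin fixed annulus around $\Gamma$. Each bounds a domain with a univalent pullback $W$, under some $f^k$ with $k<n$, which contains both $c$ and $x_{n-k}$. Thus $\diam W\ge t$. But $W\not\supset\D(c,Cr)$, since otherwise $x_k\in\Gamma$ and $r_k\lesssim d/C$. A given $W$ occurs for boundedly many $k$: if $k'$ is the largest one, all the points $x_{n-k+k'}$ lie in $\Gamma$. By (W1) and (W3) our loops have mass $o(1)$, contrary to (W2).

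It follows that a nearby $x_n$ with $n>l$ has $r_n\gtrsim r_l$. Otherwise, by $(*)$, the pullback of $\D(x_n,d/2)$ to $x_l$ would contain $x_i$, and $x_{i+n-l}$ would be too close to $x_n$. There are now two cases.

\parag{Case 1: all nearby points have $r_n\asymp d$.}
By $(*)$, the germ $h=f^{-l}\circ f^i$, with $f^{-l}(x_l)=x$, converges in the coordinate $(z-x)/r$ to an affine automorphism. It multiplies the Green function by $2^{i-l}$. So for bounded $k\in\mathbb Z$ the sets $h^k(H)$ are disjoint, and after slight shrinking they are holes near $c$. The limit of $h$ must be a nonzero translation or have a multiplier of modulus different from $1$. In both cases a finite union $W$ of these holes makes $r^{-1}\int_W|z-x|^{-1}$ as large as we like. By part (1), no point of $W$ returns to $W$. Now \eqref{nearc} contradicts \eqref{flux}.

\parag{Case 2: some nearby point has $r_n\ll d$.}
If $r_l\asymp d$, then $n<l$, and we rename $(n,l)$ as $(l,i)$. In any event we have nearby points $x_l,x_i$ with $l<i$, $r_l\ll d$ and $r_i\gtrsim r_l$.

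Choose $\Gamma$ as in $(*)$ containing these two points and no other point of $Z$. Pull it back to $x$, and then once more. We get a domain $\Omega\ni0$ of scale $\varrho=(dr/r_l)^{1/2}\gg\sqrt r$, which $f^{l+1}$ maps onto $\Gamma$ with degree two. Let $\pm y$ be the preimages of $x_i$. The only point of $Z$ which can lie in $\Omega$ is $x_{i-l-1}$, so we may assume $Z\cap\Omega\subset\{-y\}$. Likewise, the orbit of $y$ never returns to $\Omega$.

Lemma \ref{good}(a) gives an $r$-good $\Delta\subset\Omega\setminus Z$ in which $0$ and $y$ are joined by a tube $\Delta'$ of width $\asymp\varrho$ and bounded hyperbolic diameter. Choose $s\ll\varrho^2$. Then \eqref{hol} holds, and $\Phi(\varrho z)$ has a nonzero holomorphic limit. Let $U=\D(x_i,\kappa d)$, and let $W\subset\Delta'$ be its pullback to $y$.

If $r_i\asymp d$, we may take $U\subset H_i$. Every orbit then visits $W$ at most once. This gives $\varrho^2\lesssim\int_W|F|\le\int_S|z-x|^{-1}\lesssim s$, a contradiction.

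If $r_i\ll d$, then by $(*)$ there is a domain $W_0\ni0$ which $f^{i+1}$ maps onto $U$ with degree two. Its scale is $(\kappa dr/r_i)^{1/2}$, so $W_0\subset\Delta'$ for small $\kappa$. Choose also $s\ll dr/r_i$, and put $E=W\cup W_0$. Before they reach $U$, the images of $W$ and $W_0$ have diameter $O(\kappa)$ times their distance to $0$. Each contains $-y$ or a point outside $\Omega$. So they avoid $E$.

Let $g$ be the first return map to $E$. Let $\mu=g^*(|F|/F)$, with $\mu=0$ where $g$ is undefined. Sorting backward orbits by their first visit to $E\cup S$ gives $\int_E|F-g_*F|\lesssim s$. Hence
$$\int_E\big(|F|-\operatorname{Re}F\mu\big)\lesssim s.$$
So $\mu-|\Phi|/\Phi$ tends to zero in the mean on each of $W$ and $W_0$. But on these two sets $\mu$ is pulled back from one Beltrami coefficient on $U$. In the limit, the differentials obtained by transporting $\Phi$ to $U$ from $W$, and locally from $W_0$, have the same argument. They are therefore proportional. The first is bounded near the center of $U$. The second is not, because $\Phi(0)\to2$ and $0$ is critical. This is a contradiction.\QED

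\subsection{Proof of (2)}

\parag{Continuation.}
Move $\zeta$ along a segment of bounded length, and continue $\gamma$ and the markers as long as all ratios have varied by less than a small constant. Near $\infty$ the motion is $z\mapsto z+(c-\gamma)/(2z)+\cdots$, so the variation of the ratios controls $|\gamma-c|$. It also keeps the forward images of the markers at distance $\gg|x'(\gamma)-x(\gamma)|$ from $\gamma$. In particular they never meet the critical value, and the continuation of $H$ contains an isolated hole near $\gamma$. So Proposition \ref{speed} applies along the way, and the total variation is $o(1)$. The continuation therefore never stops. A diagonal argument gives (2), except for injectivity.

\parag{Injectivity.}
If $\gamma$ is not injective, it maps some segment onto a Jordan curve. Let $V$ be given by Lemma \ref{nice} for $\Delta_0$. Let $\mathcal E$ be the set of escaping points whose orbits avoid $V$. It contains $x$ and $x'$. It consists of markers if $t$ is replaced by $s$, so the preceding paragraph applies to it. We show that every $z\in\mathcal E$ extends holomorphically inside the curve. Then so does $\zeta$, which is absurd, since it takes different values at the two ends of the segment.

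We argue by descending induction on the Green function, the claim being clear near $\infty$. Let $u=f(z)$ and $\ell=|u-c|\ge s$. By the maximum principle there is an arc of diameter $\ge\ell$ in $\{\ell\le|\,\cdot-u|\le2\ell\}$ on which the Green function is larger than at $u$. This arc contains a point $u'\in\mathcal E$. Otherwise it would lie in one landing domain of $V$. The corresponding pullback of $\Delta_0$ is univalent, so by Koebe's theorem it would contain $c$, contrary to goodness.

By induction, $u(\gamma)$ and $u'(\gamma)$ extend inside the curve. They never coincide, as their high iterates have different B\"ottcher coordinates. The quotient $(u(\gamma)-\gamma)/(u(\gamma)-u'(\gamma))$ is almost constant and nonzero on the curve. By the argument principle $u(\gamma)-\gamma$ has no zero inside. So its square root $z(\gamma)$ extends.\QED

\section{Isolation below a gap}\label{s:gap}

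\begin{prop}\label{gap}
Let $H=\D(x,r)$ be a hole near $c$. If $\max(\tau_n,r)\ll R_n$ for some $n$, which may vary along the sequence, then $H$ is isolated.
\end{prop}

The set $A_n$ avoids $\D(\sqrt{R_n})$. So Lemmas \ref{good}(b) and \ref{nice} give a domain $V^0=V$ containing a disc about $0$ of radius $\gg\sqrt r$.

\parag{The principal nest.}
Let $V^{k+1}$ be the component containing $0$ of the domain of the first return map to $V^k$, if there is one. The return map $g_k:V^{k+1}\to V^k$ has degree two. The other, \emph{noncentral}, return domains are mapped univalently. Put $\mu_k=\md(V^k\setminus V^{k+1})$, so that $\mu_0\to\infty$. The next lemma is a form of Lyubich's estimate on asymmetric moduli \cite{Ly1}.

\begin{lem}\label{moduli}
If $g_k(0)\notin V^{k+1}$ and $V^{k+2}$ exists, then $\mu_{k+1}\ge\mu_0/4$.
\end{lem}

\parag{Proof.}
For disjoint pullbacks $L,L'$ of $V$, let $m(L,L')$ be the maximum of $\md(Y\setminus L)+\md(Y'\setminus L')$ over disjoint pullbacks $Y\supset L$, $Y'\supset L'$. Let $m_k$ be its infimum over pairs of landing domains of $V^{k+1}$ inside $V^k$. Each such domain other than $V^{k+1}$ has a collar of modulus $\ge\mu_k$ in its return domain. In bounding $m_k$ from below we may assume that the two lie in different return domains: apply the return map until they separate. In particular $m_0\ge\mu_0$.

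We show that $m_{k+1}\ge m_k$. Take two landing domains of $V^{k+2}$ in distinct return domains $U,U'$ of $V^{k+1}$, with $U$ noncentral. Let $L_0,L,L'$ be the images of $V^{k+2},U,U'$ under $g_k$. These are landing domains of $V^{k+1}$, and $\md(V^k\setminus L_0)=2\mu_{k+1}$. Let $Y_0,Y$ realize $m(L_0,L)$.
\begin{itemize}
\item If $U'$ is central, lifting $Y_0,Y$ gives at least $\frac12\md(Y_0\setminus L_0)+\md(Y\setminus L)+\mu_{k+1}\ge m_k$.
\item If $U'$ is noncentral and lies outside the lift of $Y$ around $U$, we get at least $\md(Y\setminus L)+2\mu_{k+1}\ge m_k$.
\item Otherwise $L,L'$ are distinct and lie in $Y$. The pair realizing $m(L,L')$ then lies in $Y$ and lifts univalently.
\end{itemize}
Finally, if $L_0\ne V^{k+1}$, then $m_k\le\md(V^k\setminus L_0)+\mu_k\le2\md(V^k\setminus L_0)=4\mu_{k+1}$.\QED

\parag{Proof of Proposition \ref{gap}.}
Suppose that a point $z\in H$ returns to $\D(c,Cr)$. Put $\varrho=\sqrt r$ and $B=\D(C'\varrho)$ with $C'$ large. Let $j+1$ be the first return time. The image of the doubled hole under $f^j$ omits $0$, so $|Df^j(z)|\lesssim1/\varrho$. Pull $B$ back along $z,\dots,z_j$. If this is univalent, the pullback contains $c$ and has diameter $\gtrsim r$. If not, an intermediate pullback has the same two properties. So $B$ has a pullback $W\ni0$, of positive time, with $\diam W\gtrsim\varrho$.

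Call $k$ \emph{wide} if $k=0$ or $g_{k-1}(0)\notin V^k$. For wide $k$, the moduli $\mu_k$ tend to infinity uniformly. Let $\Lambda\to\infty$ slowly, and take the last wide $k$ with $V^k\supset\D(\Lambda\varrho)$. Then $W\subset V^{k+1}$. Put $g=g_k$, and let $p\le\infty$ be minimal with $g^p(0)\notin V^{k+1}$. If $p<\infty$, the next wide index is $k+p$, and $V^{k+p+1}$ has diameter $\ll\varrho$ or does not exist. The map $W\to B$ is an iterate of the first return map to $V^k$, say the $i$-th.

Suppose that $i>p$. Then $g^p(W)$ lies in a noncentral return domain, with a collar of modulus at least $\min(\mu_k,\md(V^k\setminus B))$. Pulling back with degree two gives $\md(V^{k+p}\setminus W)\to\infty$. Hence $B\subset V^{k+p}$ and $W\subset V^{k+p+1}$, a contradiction.

So $g^i(W)=B$. Then $g(0)\in B\cup V^{k+1}$ lies deep inside $V^k$. Rescale the plane, and $\varrho$ with it, so that $g''(0)=2$. By Koebe's theorem $V^{k+1}$ exhausts $\C$, and $g(z)=g(0)+(1+o(1))z^2$ as long as $z^2$ lies deep inside $V^k$. The set $g(W)$ contains a point of modulus $\gtrsim\max(\varrho^2,|g(0)|)$. If this maximum were $\gg\max(1,\varrho)$, the orbit of that point would move outwards and never reach $B$. Hence $\varrho$ and $g(0)$ are bounded, and $g$ converges to a quadratic polynomial.

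Take a disc $H'=\D(y,\kappa\varrho)$ whose double $f$ maps injectively into $H$. Let $\nu$ be the first time at which $|g^\nu(y)|$ exceeds a large constant. Every fixed iterate of $g$ is injective on $g^\nu(H')$, which forces $\diam g^\nu(H')\to0$. The disc $D=\D(g^\nu(y),1)$ contains at most one point of the $g$-orbit of $0$. So its pullback to $y$ has degree at most two, and surrounds $H'$ with an annulus of modulus tending to infinity. This pullback therefore contains $B$. Then $D$ contains both $g^\nu(0)$ and $g^{\nu+i}(0)$, a contradiction.\QED

\section{Balanced critical orbits}\label{s:bal}

Fix $G$. Say that $f$ is \emph{balanced up to $N\le\infty$} if it has no attracting cycle and
$$|c_n|\le G,\qquad 0<R_n\le G\tau_n\qquad(1\le n\le N).$$
In this section constants depend on $G$, and indices are at most $N$. For $n\ge2$, let $\rho_n$ be the hyperbolic density of $X_n=\C\setminus A_n$. Let $\delta_n(z)$ be the distance from $z$ to the \emph{second} nearest point of $A_n$. This function is $1$-Lipschitz.

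\subsection{Geometry of the orbit}

\begin{lem}\label{basic}
Let $f$ be balanced up to $N$.
\begin{enumerate}[\rm(i)]
\item If $f^n$ is injective on $\D(c,\varrho)$, then $\varrho\lesssim R_n$. Also $\tau_n\asymp R_n$.
\item $f^n$ is injective on $\D(c,\kappa R_n)$, and the images of this disc up to time $n$ are disjoint.
\item $R_m\asymp R_n$ for $n\le m\le2n$.
\item $\delta_n(c_e)\asymp a_eR_n$ for $e<n$.
\item A round annulus in $X_n$ of bounded size which surrounds two points of $A_n$ has bounded modulus. On bounded sets $\rho_n\gtrsim1/\delta_n$.
\end{enumerate}
\end{lem}

\parag{Proof.}
(i) Let $|c_p-c|=R_n$ with $p\le n$. The set $f^p(\D(c,\varrho))$ omits $c$, so $a_p\varrho\le4R_n$. If $\varrho/R_n$ were large, $f^p$ would map $\D(c,\varrho/2)$ compactly into itself and give an attracting cycle. By Koebe's theorem $f^n$ is injective on $\D(c,\tau_n/4)$, so $\tau_n\lesssim R_n$.

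(ii) Suppose that the images at times $e<e'$ meet. Then $a_{e'}R_n\lesssim d_{e'}\lesssim\kappa(a_e+a_{e'})R_n$, so $a_{e'}\lesssim\kappa a_e$. Hence $f^{e'-e}$ maps $f^e(\D(c,\sqrt\kappa R_n))$ compactly into itself, which is impossible.

(iii) If $R_{n+1}/R_n$ is very small, then $|c_n|^2=R_{n+1}$ and $a_nR_n\lesssim d_n\le2\sqrt{R_n}$. Then $f^{n+1}$ maps $\D(c,\kappa R_n)$ compactly into itself. So $R_{n+1}\asymp R_n$. By (ii), at most one time in $(n,2n]$ is a return to $\D(c,\kappa R_n)$.

(iv) The lower bound follows from (ii). The upper bound is clear for $e=0$. If $R_e\le CR_n$, use $\delta_n(c_e)\le d_e$. Otherwise $e<n/2$. Take the closest return $c_p$ with $p\le n/2$. Koebe's theorem gives $|c_{e+p}-c_e|\lesssim a_eR_n$.

(v) Let $c_e,c_{e'}$ be the first two points surrounded. By (iii) and (iv), $\delta_{e'}(c_e)\asymp\delta_{e'+1}(c_e)$, which bounds the modulus. (If $e'=1$, use $|c_1-c_0|\asymp1$.) The last assertion follows from the Beardon--Pommerenke estimate \cite{BP}:
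$$1/\rho_n(z)\asymp|z-a|\Big(1+\min_{b\in A_n\setminus\{a\}}\Big|\log\frac{|z-a|}{|b-a|}\Big|\Big),$$
where $a\in A_n$ is nearest to $z$.\QED

\parag{Windows.}
Let $y_i\in X_i$ be a bounded piece of orbit, $y_{i+1}=f(y_i)$. Since $f^{-1}(X_{i+1})\subset X_i$, the map $f$ expands from $\rho_i$ to $\rho_{i+1}$. A \emph{window} is an interval $[n_1,n_2]$ over which the total expansion along this orbit is at most $1+\eta$.

Given $\ell$, for small $\eta$ all maps $f^k$ within a window are $2$-Lipschitz from the hyperbolic $\ell$-ball about $y_i$ in $X_i$ to $X_{i+k}$. Indeed, removing a point at bounded distance increases the density by a definite factor. So $X_i\setminus f^{-k}(X_{i+k})$ is far from $y_i$, and the two metrics are close on the ball.

The next lemma is an area count. Hyperbolic area on punctured spheres is also the basis of Ye's proof \cite{Ye} of Sullivan's theorem.

\begin{lem}\label{window}
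Put $\theta_i=\dist(y_i,A_i)/\delta_i(y_i)$, and fix $\kappa_1>0$. Let $\eta$ be small and $n_1$ large, depending on $\kappa_1$. If $n_2\ge2n_1$ and $\theta_i\ge\kappa_1$ on $[n_1,2n_1]$, there is $1\le q\le n_1$ such that, for $2n_1\le i\le n_2-q$,
$$|y_{i+q}-y_i|\lesssim\delta_i(y_i),\qquad \theta_i^C\delta_i(y_i)\lesssim\delta_{i+q}(y_{i+q})\lesssim\delta_i(y_i).$$
\end{lem}

\parag{Proof.}
By Lemma \ref{basic}(v), $X_i$ has no short closed geodesic. The complement of its small cusp neighborhoods is thus connected, with injectivity radius $\gtrsim1$ and area $\gtrsim i$. For a large constant $\ell$, the $\ell$-balls about $y_i$ in $X_i$, $n_1\le i\le2n_1$, have area greater than $100$. Their areas in $X_{2n_1}$ are no smaller, and $X_{2n_1}$ has area less than $4\pi n_1$. So two of them meet. Let $q$ be the difference of their indices.

Iterating a common point gives, for each later $i$, a point $w$ within $2\ell$ of $y_i$ in $X_i$ and within $2\ell$ of $y_{i+q}$ in $X_{i+q}$. As $\rho_n\gtrsim1/\delta_n$ and $\delta_{i+q}\le\delta_i$, the upper bounds follow. Moreover $\varrho=\dist(w,A_i)\gtrsim\theta_i^C\delta_i(y_i)$, and $f^q$ maps $\D(w,\varrho/2)$ into $\D(w,C\delta_{i+q}(y_{i+q}))$. The absence of attracting cycles gives the lower bound.\QED

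\subsection{Decay of the spacing}

\begin{prop}\label{decay}
If $2\le j<n\le N/2$ and $e<n$, then
$$\log\frac{R_j}{R_n}\lesssim\log^2\Big(2+\frac{\delta_j(c_e)}{\delta_n(c_e)}\Big).$$
\end{prop}

The idea is a quantitative form of Fatou's theorem that a parabolic basin contains a critical point. In a long window the critical orbit is carried along with $y_i$, so it cannot make much closer returns.

\parag{Proof.}
Put $\e=\kappa\delta_n(c_e)/\delta_j(c_e)$, with $\kappa$ so small that constants can be absorbed into powers of $\e$. Lemma \ref{basic} gives, for $a<i$ and $\theta\le1$,
\begin{equation}\label{U}
f^k\text{ injective on }\D(c_a,\theta\delta_i(c_a))\quad\Longrightarrow\quad R_{i+k}\gtrsim\theta R_i.
\end{equation}

Choose a point $w$ halfway between $c$ and the boundary of the disc in Lemma \ref{basic}(ii) for time $2n$. For $j\le i\le n$ put $y_i=f^{e+i-j}(w)$ and $b_i=a_{e+i-j}R_n$. The discs $B_i=\D(y_i,\kappa b_i)$ are disjoint and avoid $A_{2n}$, and the iterates between them have bounded distortion.

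The disc $\D(y_i,\delta_i(y_i))$ contains at most one point of $A_i$. So its pullback to $y_j$ has degree at most two and contains at most one point of $A_j$. Comparing moduli around $B_i$ and $B_j$ gives
$$b_i\lesssim\dist(y_i,A_i)\le\delta_i(y_i)\lesssim\e^{-2}b_i.$$
The total expansion on $[j,n]$ is $O(1/\e)$, so this interval splits into $O(\log(1/\e))$ windows. It suffices to prove $R_{n_2}\ge\e^CR_{n_1}$ for each window. By Lemma \ref{basic}(iii), we may assume that $n_1$ and $n_2/n_1$ are large.

\parag{Step 1: cusps.}
Suppose that $|y_i-c_a|\le\kappa_1\delta_i(y_i)$ for some $i\le2n_1$ in the window and some $a<i$, where $\kappa_1$ is a small constant. The circle about $c_a$ through $y_i$ is short in $X_i$, so its images remain short throughout the window. By the maximum principle, the $k$-th image of the enclosed disc has diameter much smaller than $\delta_{i+k}(c_{a+k})\le|c_{a+k}-c|$. Hence $f$ is injective at every step, and \eqref{U} finishes the proof.

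Otherwise Lemma \ref{window} gives a period $q$. Put $g=f^q$ and $u_i=|y_{i+q}-y_i|$. For $2n_1\le i\le n_2-q$ we have $b_i\lesssim u_i\lesssim\e^{-2}b_i$ and $\e^C\le b_{i+q}/b_i\le\e^{-C}$. Define the \emph{width} $\omega_i$ as the largest $\omega\ge1$ such that
$$|g'-1|\le1/(10\omega)\quad\text{on }\D(y_i,\omega u_i),$$
or as $1$ if there is no such $\omega$.

\parag{Step 2: small widths are rare.}
Let $E$ be a large constant. Call $i$ \emph{degenerate} if $u_i\le\theta^E\dist(y_i,A_{2q})$, where $\theta=\e/\omega_i$. We show that then $R_i\gtrsim R_{n_1}$.

Normalize $u_i=1$. The branch $\psi$ of $g^{-1}$ sending $y_{i+q}$ to $y_i$ is univalent on $\D(y_i,\theta^{-E})$. On $\D(y_i,\theta^{-E/4})$ its derivative is $\lambda(1+O(\theta^{3E/4}))$, with $\e^C\le|\lambda|\le\e^{-C}$. The definition of $\omega_i$ forces $|\lambda-1|\gtrsim1/\omega_i$. So $\psi$ has a fixed point $p$ within $\theta^{-C}$ of $y_i$. We have $|\psi'(p)|\le1$, as there is no attracting cycle. As long as $\psi^l(y_i)$ stays near $p$, it equals $y_{i-lq}$, because $g$ is injective on the range of $\psi$.

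If $|\psi'(p)|\le1-\theta^{E/2}$, then $\psi$ maps $\D(p,\theta^{-E/5})$ into itself. Otherwise $\psi^l$ is uniformly bi-Lipschitz on this disc for $l\le\theta^{-E/2}$. The disjointness of the $B_{i-lq}$ then allows only $\theta^{-C}$ values of $l$ with $i-lq\ge2n_1$. Here $C$ does not depend on $E$. In both cases the disc pulls back univalently to an index $i'\in[2n_1,3n_1]$, where it covers $\D(y_{i'},10\delta_{i'}(y_{i'}))$. Now \eqref{U} gives $R_i\gtrsim R_{n_1}$.

Discard all indices up to the last degenerate one. The remaining ones satisfy $b_i\ge(\e/\omega_i)^C\delta_{2q}(y_i)$. Otherwise $y_i$ and $y_{i+q}$ would both lie in a disc $\D(c_a,\e\delta_{2q}(c_a))$ with $a<2q$, contrary to Lemma \ref{basic}(ii) and (iv). Sum the areas of the $B_i$ in $X_{2q}$, whose area is less than $4\pi q$. We find a constant integer $m$ and a residue class modulo $q$ in which
\begin{equation}\label{rare}
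\sum\omega_i^{-m}\le\e^{-m-1}.
\end{equation}
From now on we use only the remaining indices of this class. Let $W\ge W_0=\e^{-m-3}$, and let $L$ be a large constant.

\parag{Step 3: wide stretches carry the critical orbit.}
Suppose that the widths at $i,i+q,\dots,i+lq$ are at least $LW$. We claim that $g^l$ is injective on $\D(y_i,2Wu_i)$.

We use an interpolating vector field (compare \cite{GV}). Let $Th=h\circ g$ and
$$v=\sum_{k=1}^{m+1}\frac{(-1)^{k-1}}k(T-1)^k\,\mathrm{id}.$$
On the inner half of a disc of large width $\omega$,
$$v=(g-\mathrm{id})(1+O(1/\omega)),\qquad g'v/(v\circ g)=1+O(\omega^{-m-1}).$$
Indeed, rescale to the unit disc and write $g=\mathrm{id}+\vartheta h$ with $\vartheta=1/\omega$. As a formal series in $\vartheta$, $\log T$ is a derivation commuting with $T$, and $(T-1)^k\mathrm{id}=O(\vartheta^k)$. Schwarz's lemma in $\vartheta$ gives both estimates.

Follow a point $z\in\D(y_i,2Wu_i)$ under $g$, together with $y_i$. The integral of $dz/v$ between the two points changes by $O(\omega^{-m})$ at each step. By \eqref{rare} it remains $O(W)$. So $z$ stays in the successive discs, on which $g$ is injective. This proves the claim.

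If moreover $c_a\in\D(y_i,Wu_i)$ with $a<i$, then $|c_{a+q}-c_a|\le2u_i$, and \eqref{U} gives
\begin{equation}\label{carry}
R_{lq}\gtrsim R_{a+q+1}.
\end{equation}
At our first index, the disc $\D(y_i,W_0u_i)$ meets $A_i$. So either $R_{n_2}\gtrsim R_{n_1}$ and we are done, or there is an index $i_1$ with $\omega_{i_1}\le LW_0$ and $R_{i_1}\gtrsim R_{n_1}$.

\parag{Step 4: small widths reproduce.}
Suppose that $\omega_i\le W$ and $R_{k'q}\le\kappa R_{kq}$, with $\kappa$ small and $i+k'q\le n_2-q$. Lemma \ref{basic}(iii) forces $k'\ge10k$. We claim that $\omega_{i+lq}\le L^2W$ for some $l\in[k,k']$.

Suppose not, and put $i'=i+kq$. By \eqref{carry}, the disc $\D(y_{i'},LWu_{i'})$ misses $A_{kq}$. So the branch $\phi$ of $g^{-k}$ sending $y_{i'}$ to $y_i$ is univalent on it. Its range contains $y_{i+q}$. Hence $\phi(y_{i'+q})=y_{i+q}$, and $\phi$ commutes with $g$. Koebe's theorem gives $\omega_i\gtrsim LW$, a contradiction.

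Now let $k_1=\lceil i_1/q\rceil$, and let $k_{\nu+1}$ be minimal with $R_{k_{\nu+1}q}\le\kappa R_{k_\nu q}$. Put $I=\lceil\log(1/\e)\rceil$, and let $D$ be a large integer constant. If $R_{n_2}/R_{n_1}$ is less than a sufficiently high power of $\e$, the window has room for $DI$ intervals $[k_{2\nu-1},k_{2\nu}]$. Divide them into $I$ consecutive groups of $D$, and choose one interval from each group. Starting at $i_1$, apply the claim to the chosen intervals in decreasing order.

Since $k_{\nu+1}\ge10k_\nu$, different choices end at different indices. We obtain $D^I$ indices of width at most $L^{2I+1}W_0\le\e^{-C}$, with $C$ independent of $D$. For large $D$ this contradicts \eqref{rare}.\QED

\subsection{The critical orbit enters a disc by jumps}

\begin{lem}\label{entry}
Fix a small $\kappa_0>0$, and let $\D(x,3s)$ be bounded. Suppose that there is no $q\ge1$ such that
\begin{equation}\label{rec}
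f^q\text{ is injective on }\D(x,s/100),\quad|f^q(x)-x|\le\kappa_0s,\quad\tfrac12\le|Df^q(x)|\le2.
\end{equation}
If $c_n\in\D(x,2s)$, then there is $e\le n$ with
$$|c_e-x|<\min(3s,\dist(x,A_e)),\qquad d_e\gtrsim s.$$
Here $d_0=\infty$, and the constant depends on $G$ and $\kappa_0$.
\end{lem}

\parag{Proof.}
We measure lengths in units of $s$. Let $F_m$ be the disc about $x$ of radius $\min(3,\dist(x,A_m))$. Call $e$ a \emph{record} if $c_e\in F_e$, and stop at the first record in $\D(x,2)$. A record reduces the radius by at most $d_e$, and the total reduction exceeds $1$. Suppose that $d_e\le\e$ for all records, with $\e$ small. We first note a packing bound.

\begin{itemize}
\item[$(**)$] In a time interval of length $m$, at most $y^{-C}$ points $c_e$ with comparable $a_e$ lie in $F_m$ at distance $\ge y$ from its boundary.
\end{itemize}
Indeed, let $c_a$ be the first of them. The branches $\phi_e$ of $f^{a-e}$ sending $c_e$ to $c_a$ are univalent on $F_m$. Koebe's theorem bounds $|\phi_e(x)-c_a|$ and $|\phi_e'(x)|^{\pm1}$ by $y^{-C}$. If there are too many, two of them have almost the same value and almost the same modulus of derivative at $x$. Then $\phi_{e'}^{-1}\circ\phi_e=f^{e'-e}$ satisfies \eqref{rec}.

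Apply Lemma \ref{window} to the critical orbit itself. By Lemma \ref{basic}, $\delta_i(c_i)\asymp d_i$ and $\rho_i(c_i)a_i\asymp1/R_i$. So each unit increase of $\log(1/R_i)$ takes $O(1)$ windows, and within a window $d_i$ is proportional to $a_i$ up to a bounded factor. We may ignore a bounded number of initial indices.

Consider a window $[n_1,n_2]$ whose records have $d_e\le d$. Put $y=d^\alpha$, $L=\lceil y^{-C'}\rceil$ and $m=3Ln_1$, with $C'$ large and then $\alpha$ small. Apply $(**)$ to $F_{n_1}$, and sum over the dyadic sizes of $d_e$. The records before time $m$ reduce the radius by at most $y+CLy^{-C}d\le2y$.

Suppose that a later record $c_e$ of the window is at distance $\ge2y$ from $\partial F_m$. Follow the chain $c_e,c_{e-q},\dots,c_{e-Lq}$, whose steps are $O(d_{e-lq})$. We have $a_{e-lq}\le10a_e$ along it. Indeed, at a first violation the chain has moved by only $O(Ld)$, so a branch of $f^{-lq}$ maps $\D(c_e,y)$ over its closure. This would give an attracting cycle. By $(**)$, some point of the chain has $a_{e-lq}\le a_e/2$. Restart from that point, and repeat. The total displacement is $O(Ld)<y$, so the chain stays in $F_m$ while its index drops below $m$. This is absurd.

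Thus the window reduces the radius by $O(d^\alpha)$. Let $e_0$ be the first record. Then $\delta_{e_0+1}\lesssim1$ on $\D(x,3)$. Proposition \ref{decay} shows that the records of the $\nu$-th window after $e_0$ have $d_e\le C\exp(-\kappa\sqrt\nu)$, except in the $O(1)$ windows meeting $[N/2-1,N]$. The total reduction is at most
$$C\e^\alpha+C\sum_\nu\min\big(\e,C\exp(-\kappa\sqrt\nu)\big)^\alpha,$$
which is less than $1$ for small $\e$.\QED

\subsection{Absence of holes}

\begin{prop}\label{deep}
Suppose that $c$ lies in the Julia set and that $f$ is balanced up to $\infty$. Let $P$ be the closure of the orbit of $c$, and $K=K(c)$. Then $\dist(z,K)/\dist(z,P)\to0$ as $z\notin K$ tends to $K$.
\end{prop}

\parag{Proof.}
Non-normality at $c$ gives $R_n\to0$. By Lemma \ref{basic}(iv) and (v), $P$ is uniformly perfect. Let $X$ be the unbounded component of $\C\setminus P$, and put $s(x)=\dist(x,P)$. On bounded sets the hyperbolic density of $X$ is $\asymp1/s$. A domain with uniformly perfect boundary satisfies a linear isoperimetric inequality \cite{FR}. Apply this to $X\cup\{\infty\}$. We see that a hyperbolic $\ell$-ball close to $P$ contains $\gtrsim\exp(\kappa\ell)$ points at mutual distances at least $1$.

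\parag{Step 1: coincidences.}
We claim that for some constant $\ell$, every such ball contains points $x$ and $f^q(x)$, $q\ge1$, such that
\begin{equation}\label{coin}
f^q\text{ is injective on }\D(x,\kappa s(x)),\qquad|Df^q(x)|\,s(x)\asymp s(f^q(x)).
\end{equation}
If \eqref{rec} holds with $s=s(x)$ at some point of the ball, it suffices to enlarge $\ell$ by one. Otherwise Lemma \ref{entry} gives an index $e$ for each $x$ in it. The branch $\phi_x$ of $f^{-e}$ sending $c_e$ to $c$ is defined on $\D(x,|c_e-x|)\cup\D(c_e,d_e)$. With $\sigma(x)=s(x)/a_e$, we get
$$|\phi_x(x)-c|\asymp|\phi_x'(x)|\,s(x)\asymp\sigma(x).$$
Since $d_e\gtrsim s(x)$, there is $j>e$ with $R_j\asymp\sigma(x)$, and then $\delta_j(c_e)\asymp s(x)$.

Let $x'$ be within distance $1$ of $x$, with indices $e',j'$, and say $j<j'$. Then $\delta_j(c_{e'})\lesssim s(x)\asymp\delta_{j'}(c_{e'})$. Proposition \ref{decay} gives $\sigma(x)\asymp\sigma(x')$. So $\log\sigma$ varies by $O(\ell)$ on the ball. For large $\ell$, two of our separated points $x,x'$ have comparable $\sigma$ and have $|\phi_x(x)-\phi_{x'}(x')|$ much smaller than $\sigma$. If $e\le e'$, then $f^{e'}\circ\phi_x=f^{e'-e}$ sends $x$ close to $x'$. Hence $e<e'$, and \eqref{coin} holds.

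\parag{Step 2: a backward orbit.}
The quotient of the hyperbolic densities of $X$ and $\C\setminus K$ is $\asymp\dist(z,K)/s(z)$ on bounded sets, and it does not decrease under $f$. If the proposition fails, compactness gives a backward orbit $z_{-n}\notin K$ along which this quotient decreases to a positive limit. Then $s(z_{-n})\asymp\dist(z_{-n},K)\to0$.

For a large fixed $n_0$, the expansion from $z_{-n}$ to $z_{-n_0}$ is close to $1$. As for windows, all the iterates between these times are $2$-Lipschitz on the $(\ell+1)$-balls.

Take $x,q$ from Step 1 in the ball about $z_{-n}$, with $n\to\infty$. Suppose that $q\ge n-n_0$. The map $f^{n-n_0}$ sends the disc in \eqref{coin} over a disc of definite size. On the latter, $f^{q-n+n_0}$ converges to a constant in $P$. By Sullivan's theorem and the classification of Fatou components, there is an attracting or a parabolic cycle. This is impossible, as $c$ is in the Julia set.

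So $q<n-n_0$, and $f^{n-n_0}(x)$ is within $2\ell$ of both $z_{-n_0}$ and $z_{-n_0-q}$. This bounds $q$, and we may assume that it is constant. The same argument then shows that $z_{-k}$ and $z_{-k-q}$ are within $4\ell$ for all $k\ge n_0$. Hence $z_{-kq}$ converges to a fixed point $p$ of $f^q$. Its multiplier is not $1$, so $|z_{-kq}-p|\asymp\dist(z_{-kq},K)$. The holes at these points are disjoint, so the multiplier cannot have modulus $1$. Thus $p$ is repelling.

Apply Lemma \ref{entry} at $x=z_{-kq}$ with $s=s(x)$. For small $\kappa_0$, \eqref{rec} is impossible, since $x$ cannot return to its own hole. We get $c_e$ within $O(s)$ of $p$ with $d_e\gtrsim s$. By linearization, some $f^{lq}$ with $l\to\infty$ maps $\D(c_e,\kappa s)$ injectively to definite size. Lemma \ref{basic}(i) gives $d_{e+lq}\gtrsim1$. But $d_n\to0$ for every bounded orbit.\QED

\subsection{Proofs of Lemma \ref{iso} and Corollary \ref{hairy}}

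\parag{Proof of Lemma \ref{iso}.}
Let $c=c_*$. If $\inf_n\tau_n/R_n=0$, apply Proposition \ref{gap}, with $n$ varying slowly. Otherwise $f$ is balanced up to $\infty$, and Proposition \ref{deep} shows that there is no hole near $c$.

Let $x=c$, and let $N\to\infty$ be the time in the definition of the hole. The $H_n$ are disjoint, so $\tau_n\gtrsim r$ for $n\le N$. If $\min_{n\le N}\tau_n/R_n\to0$, apply Proposition \ref{gap}. Otherwise $f$ is balanced up to $N$ with a fixed $G$. By continuity $f_{c_*}$ is balanced up to $\infty$. We derive a contradiction.

Fix $n$, and put $m=N-n$. Then $R_m\asymp\tau_N\lesssim r$. Let $s=Da_mr$, where $D$ is a large constant independent of $n$. For every fixed $L$, the disc $\D(c_m,s)$ meets $A_{m-L}$. Otherwise it pulls back univalently to $c_L$. Since $f^L$ is almost affine near $c$, the map $f^m$ would be injective on $\D(c,Dr/8)$, contrary to Lemma \ref{basic}(i).

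Let $L\to\infty$ slowly. The point $c_m$ does not return to $H_m$, so Lemma \ref{entry} gives $e\le m-L$ with $|c_e-c_m|<3s$ and $d_e\gtrsim s$. For fixed $n$ the radius $s$ is bounded below. By Lemma \ref{basic}, a disc of definite size about $c_e$ has disjoint bounded images for $\min(e,L)$ steps. If $e\to\infty$, then $f_{c_*}$ has a disc in $K(c_*)$ with pairwise disjoint images. This is impossible, because its bounded Fatou components are eventually Siegel discs.

So $e$ is bounded. Let $P$ be the closure of the orbit of $c_*$ under $f_{c_*}$. The backward orbit $z_{-n}=\lim c_{N-n}$ satisfies
$$\dist(z_{-n},P)\lesssim|Df_{c_*}^n(z_{-n})|^{-1}\asymp\dist(z_{-n},K(c_*))$$
uniformly in $n$. This contradicts Proposition \ref{deep}.\QED

\parag{Proof of Corollary \ref{hairy}.}
The parabolic case was treated in the proof of Theorem \ref{main}. Let the cycle be irrationally indifferent. By Proposition \ref{deep} and Theorem \ref{main}, it is enough to show that $\inf_n\tau_n/R_n>0$.

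Suppose not. By continuity, there are parameters $c\to c_*$ at which this cycle is Siegel of bounded type and $\tau_n\ll R_n$ for some $n$. Lemmas \ref{good} and \ref{nice} give domains $V$ shrinking to $0$. One Siegel disc of the cycle is bounded by a Jordan curve through $0$ \cite{Zh}, on which an iterate of $f$ is conjugate to an irrational rotation. Every point of this curve enters $V$, so the curve misses $\partial V$. The Siegel disc therefore lies in $V$. But the cycle stays away from $0$.\QED

\end{document}
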